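\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=17cm,textheight=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\Rep}{\mathsf{Rep}}
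\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\RT}{\operatorname{RT}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\begin{center}
\textbf{\LARGE Dimensional Reduction, Partial Surgery and\\[0.5ex] Weakly Group-Theoretical Modular Categories}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the dimensional reduction to dimension three of any extended topological field theory of dimension at least four yields only weakly group-theoretical modular categories. The underlying obstruction needs neither finiteness nor semisimplicity of the higher-dimensional theory. It implies, for instance, that any invariant of four-manifolds which satisfies a surgery formula and reduces on the circle to $\mathrm{SU}(2)$ Chern-Simons theory at level $k\neq 2$ vanishes on products with a circle after a single connected sum with $\Sp^2\times\Sp^2$. In this sense the Crane-Frenkel problem has no stable solution in characteristic zero.
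\end{abstract}

\tableofcontents

\section{Introduction}
This article addresses the question which three-dimensional topological field theories come from higher dimensions.

A topological field theory $Z$ of dimension $3+r$ and a closed oriented $r$-dimensional manifold $T$ determine a three-dimensional theory $\Red_TZ=Z(-\times T)$. If $Z$ is extended (which will always mean once-extended, with values in complex 2-vector spaces), this reduction is a finite sum of Reshetikhin-Turaev theories $\RT(\cC)$ of modular categories $\cC$ \cite{bdsv,lim}. Qiu and Wang \cite{qw} ask for the categories that dimensional reduction produces. M\"uller and Woike \cite{mw} decompose the reduction of an orbifold theory and deduce that Dijkgraaf-Witten theories reduce to sums of Dijkgraaf-Witten theories. The older question behind this goes back to Crane and Frenkel \cite{cf}: can the Chern-Simons theories built from quantum groups be obtained by reduction from dimension four?

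We give an answer for all extended theories, in all dimensions and for all $T$. Recall that a fusion category is \emph{weakly group-theoretical} if it is Morita equivalent to an iterated extension of finite groups \cite{eno2}. By \cite{natale}, a modular category with this property is obtained by gauging a finite symmetry group of a pointed category, or of the product of a pointed category and an Ising category.
\\[2ex]
\noindent\textbf{Theorem~\ref{thmextended}.} {\slshape Let $T$ be a closed connected oriented manifold of dimension $r\ge1$ and $Z$ an extended topological field theory of dimension $3+r$. Then every modular category $\cC$ occurring in $\Red_TZ$ is weakly group-theoretical. If $r$ is odd, $\cC$ has a symmetric fusion subcategory that equals its own centralizer.}
\\[2ex]
This is deduced from a statement that assumes much less than an extended theory. The generality matters for the Crane-Frenkel problem, because the four-dimensional theories one hopes for resemble Floer theory: they need not be semisimple, finite-dimensional or defined on all cobordisms. We only keep one feature. A \emph{lift of $\cC$ along $T$} is an invariant of $(3+r)$-manifolds bounded by copies of $\Sp^1\times\Sp^1\times T$ which agrees with $\RT(\cC)$ on products and obeys the link surgery formula (Definition~\ref{deflift}). Anomalies and twists by symmetries are allowed. The lift is \emph{stable} if it is non-zero on one explicit test manifold (Definition~\ref{defstable}). For $T=\Sp^1$ it is enough that it survives connected sum with $\Sp^2\times\Sp^2$.
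\\[2ex]
\noindent\textbf{Theorem~\ref{thmmain}.} {\slshape A modular category with a stable lift along a manifold of dimension $r\ge1$ is weakly group-theoretical. If $r$ is odd, it has a symmetric fusion subcategory that equals its own centralizer.}
\\[2ex]
The proof uses surgery on $M\times T$ along a knot in $M$, performed only over a part $U$ of $T$. We show that, unless it gives zero, this operation colors the knot with the Kirby color of a fusion subcategory $\cC(U)$, and that complementary parts of $T$ give subcategories which are each other's centralizers (Proposition~\ref{propnet}). General position in $T$ then produces a symmetric subcategory and forces the Borromean rings to be invisible to its centralizer.

For $T=\Sp^1$ we conclude that every lift of $\mathrm{SU}(2)_k$ with $k\ne2$ has a vanishing property under stabilization like the one familiar from Donaldson theory. We also characterize the twisted Drinfeld doubles, among modular categories with positive dimensions, as those with a lift that survives connected sum with $\CP^2\#\overline{\CP}{}^2$ (Theorem~\ref{thmfour}).

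The closest earlier work is that of Lan, Kong and Wen \cite{lkw}, who argue on physical grounds that the untwisted sector of the circle reduction of a four-dimensional topological order is a minimal modular extension of its category of particles. Johnson-Freyd \cite{jf} classifies such orders in the framework of fusion 2-categories, and \cite{jfy} treats the next dimension. These results suggest Theorem~\ref{thmextended} for fully extended theories in low dimensions. They rest on finite semisimple higher categories, which are not available for lifts. The link between semisimplicity and stabilization is due to Reutter \cite{reutter} and Reutter and Schommer-Pries \cite{rsp}, and Proposition~\ref{propstable} adapts their argument. For the relation between handle slides and fusion subcategories in dimension three, see \cite{virelizier}.

\section{Modular categories and their lifts}
This section fixes notation and defines lifts. Categories are linear over $\C$. Manifolds are smooth, compact and oriented, and corners are smoothed without mention. We write $a\doteq b$ if $a=\lambda b$ for some $\lambda\in\C^\times$.

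\subsection{Modular categories and Reshetikhin-Turaev theory}
In a ribbon fusion category $\cA$, we denote by $d_x$ and $\theta_x$ the dimension and the twist of a simple object $x$, by $N_{xy}^z$ the fusion coefficients, and by $S_{xy}$ the value of the Hopf link. The $d_x$ are non-zero real numbers \cite{eno1}. A fusion subcategory $\cD$ has the \emph{Kirby color} $\omega_\cD=\sum_{x\in\cD}d_x\,x$ and the dimension $\dim\cD=\sum_{x\in\cD}d_x^2>0$; such sums run over simple objects. Its \emph{centralizer} $\cD'$ consists of the objects having trivial double braiding with all of $\cD$. Objects of $\cA'$ are called \emph{transparent}. We use the following standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A $0$-framed meridian colored by $\omega_\cD$ acts on an object as $\dim\cD$ times the projection onto its largest subobject in $\cD'$. If $\cA$ is modular, then $\cD''=\cD$ and $\dim\cD\cdot\dim\cD'=\dim\cA$ \cite{mueger}.
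\item\label{F2} Let $\Rep(G)\subset\cA$ be a Tannakian subcategory. The de-equivariantization $\cA_G$ is a $G$-graded fusion category with $G$-action. Its equivariantization is $\cA$, and its neutral component is $(\Rep(G)')_G$. If $\Rep(G)$ is transparent and has trivial twist, then $\cA_G$ is ribbon, $G$ acts by ribbon equivalences, and the free module functor $F:\cA\to\cA_G$ is a faithful dominant ribbon functor. In that case the simple summands of $F(X)$, for $X$ simple, form one $G$-orbit, and $F(\omega_\cA)=|G|\,\omega_{\cA_G}$ \cite{bruguieres,dgno}.
\end{enumerate}

From now on $\cC$ is a modular category and $K$ the complex vector space with basis its simple objects. Let $M$ be a connected 3-manifold whose boundary is identified with $k\ge1$ copies of $\Sp^1\times\Sp^1$, and let $L$ be a framed oriented link with $n\ge0$ components in its interior. The Reshetikhin-Turaev construction \cite{turaev} gives a multilinear map
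\[
\tau(M,L;-):K^n\longrightarrow K^{\otimes k}\ ,
\]
defined up to one overall non-zero factor. To find the coefficient of $x_1\otimes\dots\otimes x_k$, one fills the boundary with solid tori in which $\{1\}\times\Sp^1$ bounds, colors their cores by the $x_i$, and evaluates the resulting link in a closed manifold.

\subsection{Lifts along a manifold}
Fix a closed connected manifold $T$ of dimension $r\ge1$. A \emph{manifold over $T$} will be a connected $(3+r)$-manifold $W$ whose boundary is identified with $k\ge1$ copies of $\Sp^1\times\Sp^1\times T$, together with a map $W\to T$ extending the projections on the boundary. Two of them are \emph{equivalent} if there is a diffeomorphism relative to the boundary under which the maps to $T$ are homotopic relative to the boundary. A \emph{piece} is a manifold over $T$ with $k=1$. For $(M,L)$ as above and pieces $Q_1,\dots,Q_n$, we denote by
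\[
M[L;Q_1,\dots,Q_n]
\]
the manifold over $T$ obtained from $M\times T$ by replacing the tubular neighborhood $\Sp^1\times\D^2\times T$ of $L_i\times T$ by $Q_i$.

\begin{definition}\label{deflift}
A \emph{lift of $\cC$ along $T$} assigns to each equivalence class of manifolds $W$ over $T$ with $k$ boundary components a vector $I(W)\in K^{\otimes k}$, defined up to a non-zero factor, such that for all $M$, $L$ and $Q_i$
\begin{equation}\label{eqnlift}
I(M[L;Q_1,\dots,Q_n])\doteq\tau(M,L;I(Q_1),\dots,I(Q_n))\ .
\end{equation}
\end{definition}

For empty $L$ this says $I(M\times T)\doteq\tau(M)$. Nothing is required of closed manifolds, or of manifolds with other boundaries.

\begin{example}\label{exlift}
Let $Z$ be a $(3+r)$-dimensional topological field theory, not necessarily extended, with values in vector spaces or super vector spaces. Suppose that an idempotent $e\in Z(\Sp^2\times T)$ cuts out a direct summand $\RT(\cC)$ of $\Red_TZ$. Define $I(W)$ by applying $e$ to $Z(W)$ at each boundary component. This is a lift: the exterior of $L$ is connected, so $e$ can be moved from $\partial M$ to the boundaries of the $Q_i$, and \eqref{eqnlift} becomes the gluing law. The same argument applies to anomalous theories, and to theories that are only defined on cobordisms with non-empty outgoing boundary and have infinite-dimensional state spaces. It also applies to a homotopy quantum field theory with target $X$, reduced along a map $T\to X$. This case, which includes the twisted reductions $(\Red_TZ)^P$ of \cite{mw}, is the reason for recording the map to $T$.
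\end{example}

\section{Partial surgery and fusion subcategories}
Throughout this section $I$ is a lift of $\cC$ along $T$. A \emph{region} is a compact submanifold $U\subset T$ of codimension zero, and its \emph{complement} is the region $T\setminus\Int U$.

\begin{definition}
\emph{Surgery} along an embedding of $\Sp^1\times\D^2\times U$ into a $(3+r)$-manifold replaces its image by $\D^2\times\partial(\D^2\times U)$. If the embedding is the tubular neighborhood of a framed knot $c\subset M$ times $U\subset T$, we speak of \emph{partial surgery along $c$ over $U$}. The piece $Q_U$ is obtained from $\Sp^1\times\D^2\times T$ by partial surgery along the core over $U$, with the projection as its map to $T$. We set
\[
\omega_U:=I(Q_U)\in K
\]
and abbreviate $M[L;Q_{U_1},\dots,Q_{U_n}]$ to $M[L;U_1,\dots,U_n]$.
\end{definition}

Two observations will be used repeatedly. First, the part of $M[c;U]$ over $\Int U$ is $M_c\times\Int U$, where $M_c$ is the result of ordinary surgery along $c$. Second, if two embeddings of $\Sp^1\times\D^2\times U$ into a manifold over $T$ are isotopic through embeddings commuting with the maps to $T$, then the results of the surgeries are equivalent, by isotopy extension.

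\begin{lemma}\label{lemmoves}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $U$ and $\widetilde U$ are ambient isotopic, then $Q_U$ and $Q_{\widetilde U}$ are equivalent.
\item If $V$ is the complement of $U$, then $Q_V$ is equivalent to $Q_U$ with its boundary reparametrized by the rotation $(z,w)\mapsto(w,\bar z)$ of $\Sp^1\times\Sp^1$.
\item Let $U_2\subset\Int U_1$. If $c_2$ and $c_3$ are framed knots in $M\setminus c_1$ that are isotopic in $M_{c_1}$, then $M[c_1,c_2;U_1,U_2]$ and $M[c_1,c_3;U_1,U_2]$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g_s$ be an isotopy of $T$ with $g_0=\mathrm{id}$ and $g_1(U)=\widetilde U$. Choose $\rho:\Sp^1\times\D^2\to[0,1]$ equal to $1$ near the surgery tube and to $0$ near the boundary. The diffeomorphism $(p,t)\mapsto(p,g_{\rho(p)}(t))$ extends over the glued part by $\mathrm{id}\times g_1$, and $g_{s\rho(p)}$ provides the homotopy of the maps to $T$.

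(b) Apart from a collar $\Sp^1\times\Sp^1\times[0,1]\times T$, the piece $Q_U$ is
\[
(\Sp^1\times\D^2\times V)\ \cup\ (\D^2\times\D^2\times\partial U)\ \cup\ (\D^2\times\Sp^1\times U)\ \subset\ \D^2\times\D^2\times T\ .
\]
The map $(z,w,t)\mapsto(w,\bar z,t)$ carries this to the same expression with $U$ and $V$ exchanged.

(c) The isotopy times $U_2$ takes place in $M_{c_1}\times\Int U_1\subset M[c_1;U_1]$.
\end{proof}

The next result turns regions into subcategories. The identity $\cC(V)=\cC(U)'$ is an analogue of Haag duality.

\begin{proposition}\label{propnet}
Let $U$ be a region with $\omega_U\ne0$. Then $\omega_U\doteq\omega_{\cC(U)}$ for a fusion subcategory $\cC(U)\subset\cC$ that only depends on the isotopy class of $U$. The complement $V$ of $U$ satisfies $\omega_V\neq0$ and
\[
\cC(V)=\cC(U)'\ .
\]
If $U_2\subset\Int U_1$ and both $\omega_{U_1}$ and $\omega_{U_2}$ are non-zero, then $\cC(U_2)\subset\cC(U_1)$.
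\end{proposition}

\begin{proof}
Write $\omega_U=\sum_xa_x\,x$. A meridian colored by $\omega_U$ acts on a simple object $y$ by the scalar
\[
\pi_U(y)=\sum_xa_xS_{xy}/d_y\ .
\]
Since $S$ is invertible, the function $\pi_U$ determines $\omega_U$. In particular it is not zero.

Let $P$ be a pair of pants and $M=\Sp^1\times P$. The coefficients of $\tau(M)$ are the $N_{xy}^z$. Let $c_1,c_2,c_3\subset\{1\}\times P$ be parallel to the three boundary circles, framed by $P$ and oriented such that $c_3$ is homologous to $c_1+c_2$. They are meridians of the strands colored by $x$, $y$ and $z$. In $M_{c_1}$ the surface between the three curves is capped off to an annulus, so $c_2$ and $c_3$ become isotopic as framed knots. For $U_2\subset\Int U_1$, Lemma~\ref{lemmoves}~(c) and \eqref{eqnlift} therefore give $\lambda\ne0$ with
\begin{equation}\label{eqnslide}
\pi_{U_1}(x)\,\pi_{U_2}(y)=\lambda\,\pi_{U_1}(x)\,\pi_{U_2}(z)\qquad\text{whenever }N_{xy}^z\ne0\ .
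\end{equation}

Apply this to $U_1=U$ and a slightly shrunk copy $U_2$ of $U$. By Lemma~\ref{lemmoves}~(a) we may take both functions to be $\pi_U$. Let $x$ be in the support of $\pi_U$. The choice $y=1$, $z=x$ gives $\pi_U(1)=\lambda\pi_U(x)\ne0$. So $1$ is in the support, $\lambda=1$, and $\pi_U$ is constant on its support. By \eqref{eqnslide} the support contains all summands of $x\otimes y$ if it contains $x$ and $y$. The choice $y=x^*$, $z=1$ shows that it is closed under duals. It is therefore the set of simple objects of a fusion subcategory $\cA$. By \ref{F1}, a meridian colored by $\omega_{\cA'}$ also acts by a non-zero multiple of the indicator function of $\cA$. Hence $\omega_U\doteq\omega_{\cA'}$, and we set $\cC(U):=\cA'$.

By Lemma~\ref{lemmoves}~(b) and \eqref{eqnlift}, applied to a solid torus with rotated boundary and its core, $\omega_V$ is the $S$-transform of $\omega_U$. Thus $\omega_V\doteq\sum_y\pi_U(y)d_y\,y\doteq\omega_\cA$, and $\cC(V)=\cA=\cC(U)'$.

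Finally, \eqref{eqnslide} with $y=1$ and $z=x$ shows that the support of $\pi_{U_1}$ lies in that of $\pi_{U_2}$. This means $\cC(U_1)'\subset\cC(U_2)'$.
\end{proof}

Disjoint regions thus give subcategories that cannot detect the Hopf link. We need a similar statement for three regions and the Borromean rings. Let $L_1\cup L_2\cup L_3\subset\Sp^3$ be the $0$-framed unlink and $M$ the exterior of $L_1\cup L_3$. Let $m_1,m_3\subset M$ be $0$-framed meridians of $L_1$ and $L_3$, and let $\widetilde L_2\subset M$ be the $0$-framed knot that forms the Borromean rings with $L_1$ and $L_3$.

\begin{lemma}\label{lemborromean}
Let $V_1,V_2,V_3$ be regions with $V_1\cap V_2\cap V_3=\emptyset$, and let $U_i$ be the complement of $V_i$. Then
\[
M[m_1,m_3,\widetilde L_2;U_1,U_3,V_2]\qquad\text{and}\qquad M[m_1,m_3,L_2;U_1,U_3,V_2]
\]
are equivalent.
\end{lemma}

\begin{proof}
Let $\Delta\subset\C$ be an open disk around $0$, and let $\Delta_1,\Delta_3\subset\Delta\setminus\{0\}$ be disjoint closed disks. Choose a box $\Delta\times[0,1]\subset\Sp^3$ that meets $L_2$ in the vertical segment through $0$, and $L_1,L_3$ in the vertical segments through the centers of $\Delta_1,\Delta_3$. All loops below are smooth, based at $0$ and constant near the ends of $[0,1]$. Let $a_0$ and $b_0$ be loops in $\Delta\setminus(\Delta_1\cup\Delta_3)$ that go once around $\Delta_1$ and $\Delta_3$, respectively. Let $h\mapsto(\alpha(h),\beta(h))$ run once around the boundary of the unit square, starting at $(0,0)$ and pausing at each corner. Then
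\[
h\longmapsto a_0(\alpha(h))+b_0(\beta(h))
\]
is the commutator of $a_0$ and $b_0$, since one summand vanishes at each $h$. Replacing the segment of $L_2$ by the graph of this loop, framed by a constant direction in $\C$, gives $\widetilde L_2$.

As tubular neighborhood of $m_i$ we use $A_i\times[0,1]$, where $A_i$ is a thin collar of $\partial\Delta_i$ in $\Delta_i$. After surgery along $m_i$, the circles $\partial\Delta_i\times\{h\}$ bound parallel disks in the new solid torus, and these fill a copy of $\Delta_i\times[0,1]$. In $W=M[m_1,m_3;U_1,U_3]$ this copy is present over $\Int U_i=T\setminus V_i$. Hence $W$ contains, compatibly with the maps to $T$, a copy of
\[
\Omega=\{(p,h,t)\in\Delta\times[0,1]\times T\ :\ p\notin\Delta_i\text{ if }t\in V_i,\text{ for }i=1,3\}\ .
\]
Call a smooth family of loops $(\gamma_t)_{t\in V_2}$ in $\Delta$ \emph{admissible} if $\gamma_t$ avoids $\Delta_i$ whenever $t\in V_i$, for $i=1,3$. Its graphs lie in $\Omega$. After thickening them by a small disk in $\C$ and adding the part of $L_2$ outside the box, we obtain an embedding $\Sp^1\times\D^2\times V_2\to W$ over $T$. A homotopy of admissible families gives an isotopy of such embeddings. It therefore suffices to deform the constant family given by the commutator to the family of constant loops, through admissible families.

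Choose contractions $(a_s)_{s\in[0,1]}$ of $a_0$ in $\Delta\setminus\Delta_3$ and $(b_s)_{s\in[0,1]}$ of $b_0$ in $\Delta\setminus\Delta_1$, so that $a_1=b_1=0$. The sets $V_1\cap V_2$ and $V_3\cap V_2$ are closed and disjoint. Hence there are smooth functions $\rho_1,\rho_3:V_2\to[0,1]$ such that $\rho_i$ vanishes on $V_i\cap V_2$ and $\max(\rho_1,\rho_3)=1$ everywhere. We first use the homotopy
\[
h\longmapsto a_{s\rho_1(t)}(\alpha(h))+b_{s\rho_3(t)}(\beta(h))\ ,\qquad s\text{ from }0\text{ to }1\ .
\]
It is admissible: for $t\in V_1$ the first loop is $a_0$ and the second one avoids $\Delta_1$ in any case, and similarly for $t\in V_3$. At $s=1$ and for each $t$, one of the two loops is constant. We can therefore continue with
\[
h\longmapsto a_{\rho_1(t)}(s\alpha(h))+b_{\rho_3(t)}(s\beta(h))\ ,\qquad s\text{ from }1\text{ to }0\ .
\]
This stays in the image of the other loop, so it is admissible as well. It ends at the constant loops.
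\end{proof}

Let $B(x,y,z)$ be the invariant of the $0$-framed Borromean rings, extended trilinearly. The algebraic counterpart of Lemma~\ref{lemborromean} is the following.

\begin{lemma}\label{lemalgebra}
Let $\cE\subset\cC$ be a symmetric fusion subcategory and $\cD=\cE'$. Suppose that
\begin{equation}\label{eqnborromean}
B(x,\omega_\cD,z)=d_x\,d_z\dim\cD\qquad\text{for all simple }x,z\in\cD\ .
\end{equation}
Then $\cC$ is weakly group-theoretical.
\end{lemma}

\begin{proof}
By Deligne's theorem \cite{deligne}, $\cE$ is the representation category of a finite group $\Gamma$, with the braiding modified by a central element $\varepsilon$ with $\varepsilon^2=1$. The twist of $\cE$ is the action of a central element $u$ with $u^2=1$, and $d_x$ is the trace of $u\varepsilon$ on $x$. Put $N=\langle u,\varepsilon\rangle$ and $G=\Gamma/N$. Then $\Rep(G)\subset\cE$ is Tannakian with trivial twist, and \ref{F2} gives ribbon fusion categories
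\[
\Rep(N)=\cE_G\ \subset\ \cD_G\ \subset\ (\Rep(G)')_G\ .
\]
Let $\cB$ be $\cE$ or $\cD$, and let $X\in\Rep(G)'$ be simple. A simple summand of $F(X)$ centralizes $\cB_G$ if and only if its whole $G$-orbit does, hence if and only if $X$ centralizes $\cB$. It follows that $\cD_G$ is the centralizer of $\cE_G$ in $(\Rep(G)')_G$, and that the transparent objects of $\cD_G$ are those of $\cE_G$.

We claim that $\cD_G$ is pointed. Write $\omega=\omega_{\cD_G}$ and $\mu=\dim\cD_G$, and let $x,z\in\cD_G$ be simple. A transparent simple summand $g$ of $z\otimes z^*$ is invertible with $g\otimes z\cong z$. So $d_g=\theta_g=1$, which means that $g$ is the trivial character of $N$. The transparent part of $z\otimes z^*$ is therefore just the unit.

The Borromean rings can be drawn such that the component colored by $z$ is a band sum of two oppositely oriented meridians of the component colored by $x$, with the third component encircling the band. By \ref{F1}, the color $\omega$ on the third component cuts the band at the cost of a factor $\mu/d_z$. Hence
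\[
B(x,\omega,z)=\frac{\mu\,S_{xz}S_{xz^*}}{d_xd_z}\qquad\text{and}\qquad
B(x,\omega,\omega)=\frac{\mu}{d_x}\sum_zS_{xz}S_{x^*z}=\frac{\mu^2}{d_x}\ .
\]
The last step uses \ref{F1} again, since the sum is the Hopf link colored by $\omega$ and $x\otimes x^*$.

Choose a simple $X\in\cD$ with $x\subset F(X)$. Then $F(X)$ is a sum of some number $n$ of simple objects, all of dimension $d_x$. From \eqref{eqnborromean}, \ref{F2} and $\dim\cD=|G|\mu$ we get
\[
n\,d_x\,(\dim\cD)^2=B(X,\omega_\cD,\omega_\cD)=|G|^2B(F(X),\omega,\omega)=\frac{n}{d_x}(\dim\cD)^2\ .
\]
So $d_x=\pm1$ for all simple $x\in\cD_G$, and $\mu$ is the number of simple objects of $\cD_G$.

The Drinfeld center $\cZ$ of $\cD_G$ is now a modular category with integer dimensions. Its Frobenius-Perron character has the form $y\mapsto S_{yo}/d_o$ for a simple object $o$, and the orthogonality relations give $\FP\cZ=\dim\cZ/d_o^2\le\dim\cZ$. Taking square roots, we find $\FP\cD_G\le\mu$. Thus every simple object of $\cD_G$ has Frobenius-Perron dimension one, which proves the claim.

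The double braiding with the invertible objects of $\cE_G$ defines a grading of $(\Rep(G)')_G$ with neutral component $\cD_G$. By \ref{F2}, $\cC$ thus arises from a pointed category by two group extensions and an equivariantization. These operations preserve weakly group-theoretical categories \cite[Proposition~4.1]{eno2}.
\end{proof}

\begin{definition}\label{defstable}
Given a handle decomposition of $T$, ordered by index, let $U$ be the union of the handles of index less than $r/2$. A lift is \emph{stable} if $\omega_U\ne0$ for some handle decomposition.
\end{definition}

Suppose that $U$ is a disk, as one can arrange for spheres or for $\CP^2$. Then partial surgery over $U$ along a $0$-framed unknot is the connected sum with $\Sp^2\times\Sp^{r+1}$. By \eqref{eqnlift}, the lift is stable as soon as it is non-zero on one manifold of the form $(M\times T)\#(\Sp^2\times\Sp^{r+1})$. This explains the name.

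\begin{theorem}\label{thmmain}
Let $\cC$ be a modular category with a stable lift along a closed connected oriented manifold $T$ of dimension $r\ge1$. Then $\cC$ is weakly group-theoretical. If $r$ is odd, or more generally if the handle decomposition has no handles of index $r/2$, then $\cC$ has a symmetric fusion subcategory $\cE$ with $\cE'=\cE$.
\end{theorem}

\begin{proof}
Let $U$ be as in Definition~\ref{defstable} and $V$ its complement. Proposition~\ref{propnet} gives subcategories $\cE:=\cC(U)$ and $\cD:=\cC(V)=\cE'$.

Describe the handle decomposition by a Morse function. Let $\Sigma_U$ be the union of the descending manifolds of the critical points in $U$, and $\Sigma_V$ the union of the ascending manifolds of those in $V$. Both are compact, and they are finite unions of submanifolds of dimension $<r/2$ and $\le r/2$, respectively. The gradient flow moves $U$ into any neighborhood of $\Sigma_U$, and it moves any compact set disjoint from $\Sigma_U$ into $\Int V$. The same holds with $U$ and $V$ exchanged.

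By general position, $\Sigma_U$ can be isotoped off itself. So $U$ is isotopic to a region in $\Int V$, and Proposition~\ref{propnet} gives $\cE\subset\cE'$. This says that $\cE$ is symmetric. If there are no handles of index $r/2$, the argument applies to $V$ as well and gives $\cE'\subset\cE$.

In all cases, three copies of $\Sigma_V$ in general position have no common point, because their codimensions add up to at least $3r/2>r$. So there are regions $V_1,V_2,V_3$ isotopic to $V$ with empty intersection. Apply $I$ to the two manifolds in Lemma~\ref{lemborromean} and compare the coefficients of $x\otimes z$. This gives $\lambda\ne0$ with
\[
\pi_U(x)\,\pi_U(z)\,B(x,\omega_\cD,z)=\lambda\,\pi_U(x)\,\pi_U(z)\,d_x\,d_z\dim\cD\ .
\]
The support of $\pi_U$ consists of the simple objects of $\cD$, and $x=z=1$ shows $\lambda=1$. So \eqref{eqnborromean} holds, and Lemma~\ref{lemalgebra} finishes the proof.
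\end{proof}

\section{Application to extended topological field theories}
We now show that the lifts coming from extended or unitary theories are stable. For a disk in $T=\Sp^1$ this amounts to Reutter's theorem that semisimple theories are invertible on $\Sp^2\times\Sp^2$ \cite{reutter}.

\begin{proposition}\label{propstable}
Let $Z$ be a $(3+r)$-dimensional topological field theory that is extended or unitary. Let $I$ be the lift associated in Example~\ref{exlift} to a summand $\RT(\cC)$ of $\Red_TZ$. Then $\omega_U\ne0$ for every region $U$.
\end{proposition}

\begin{proof}
We may assume $U\neq\emptyset$. For a compact 3-manifold $H$ put $A(H)=Z(\partial(H\times U))$. Take an embedding $H_1\sqcup\dots\sqcup H_n\to\Int H$ and multiply it by an embedding $U\to\Int U$ that shrinks a collar. The complement of the resulting holes is a cobordism, and it defines a map $A(H_1)\otimes\dots\otimes A(H_n)\to A(H)$. These maps are invariant under isotopy of the holes and compatible with composition. They make
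\[
R_0=A(\D^3)\qquad\text{and}\qquad R=A(\Sp^1\times\D^2)
\]
into commutative algebras, where the product of $R$ uses two parallel solid tori.

Both algebras are semisimple, for the reason given in \cite[Section~2]{reutter}. Each has the form $Z(\partial([0,1]\times X))$ with the product given by stacking along the interval, where $X=\D^2\times U$ or $X=\Sp^1\times[0,1]\times U$. In the cobordism bicategory, the 1-morphism $X:\emptyset\to\partial X$ is adjoint to its reverse, and the counit induces the stacking product. If $Z$ is extended, the algebra is therefore the endomorphism algebra of the object $Z(X)$ in the semisimple category $Z(\partial X)$. If $Z$ is unitary, reflection of the interval makes the algebra a $*$-algebra that acts faithfully on itself as a Hilbert space.

A ball in the solid torus defines an algebra map $i:R_0\to R$, and a $0$-framed unknot in the ball defines an algebra map $j:R\to R_0$. The inclusion $\D^3\times U\subset\D^3\times T$, followed by the projection to $eZ(\Sp^2\times T)=\C e$, defines a character $\chi:R_0\to\C$. Let $f\in R_0$ be the primitive idempotent with $af=\chi(a)f$ for all $a\in R_0$. Put
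\[
\delta=Z(\D^2\times\partial(\D^2\times U))\in R\qquad\text{and}\qquad\delta_f=i(f)\,\delta\ .
\]
For $x\in R$, the product $x\delta$ is represented by a partial surgery along the core of the solid torus, together with a parallel hole labeled by $x$. We shrink this hole until it lies over the interior of the surgery region. There, as in Lemma~\ref{lemmoves}~(c), its core is isotopic to a small $0$-framed unknot. Hence $x\delta=i(j(x))\delta$, and so
\begin{equation}\label{eqndelta}
x\,\delta_f=\chi(j(x))\,\delta_f\qquad\text{for all }x\in R\ .
\end{equation}

Next we show $\delta_f\ne0$. Glue to the manifold representing $\delta_f$ a copy of $\Sp^1\times\D^2\times U$ with one hole $\D^3\times U$. The result is
\[
\big(\D^2\times\partial(\D^2\times U)\big)\cup\big(\Sp^1\times\D^2\times U\big)=\partial(\D^4\times U)
\]
with two holes, each the product of a ball in $\Sp^3$ and a shrunk copy of $U$. We write $\D^4=[0,1]\times\D^3$ and move the balls to the two ends. This identifies the complement of the holes with the cylinder on $\partial(\D^3\times U)$. It therefore induces a non-degenerate pairing on $R_0$. One of the holes is labeled by $f\ne0$, so $\delta_f\neq0$.

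Since $R$ is commutative and semisimple, $\delta_f^2\ne0$. By \eqref{eqndelta} we have $\delta_f^2=\delta\,\delta_f=\chi(j(\delta))\delta_f$, and hence $\chi(j(\delta))\ne0$. This number is the $e$-component of the value of $Z$ on $\D^3\times T$ after partial surgery along an unknot over a shrunk copy of $U$. It depends linearly on the $e$-component $\omega_U$ of $Z(Q_U)$. Therefore $\omega_U\ne0$.
\end{proof}

An extended three-dimensional theory is a finite direct sum of theories classified by modular categories \cite[Theorem~2]{bdsv}, and these agree with the Reshetikhin-Turaev theories \cite{lim}. Proposition~\ref{propstable}, Proposition~\ref{propnet} and Theorem~\ref{thmmain} now give:

\begin{theorem}\label{thmextended}
Let $T$ be a closed connected oriented manifold of dimension $r\ge1$ and $Z:\Cob_{3+r}\to2\Vect$ an extended topological field theory. Then
\[
\Red_TZ\cong\bigoplus_{\ell}\RT(\cC_\ell)
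\]
for finitely many weakly group-theoretical modular categories $\cC_\ell$. Each region $U\subset T$ determines a fusion subcategory $\cC_\ell(U)$, and this assignment is monotone, invariant under isotopy, and takes complements to centralizers. If $r$ is odd, or if $T$ has a handle decomposition without handles of index $r/2$, then each $\cC_\ell$ has a symmetric fusion subcategory that equals its own centralizer.
\end{theorem}

The same conclusions hold for every Reshetikhin-Turaev summand of the reduction of a unitary theory, extended or not. The decomposition formula of M\"uller and Woike carries the result over to equivariant theories:

\begin{corollary}
Let $G$ be a finite group, $Z$ an extended $G$-equivariant theory of dimension $3+r$, and $P$ a $G$-bundle over $T$. If the $\Aut(P)$-crossed category that $(\Red_TZ)^P$ assigns to the circle has a simple unit, then it is weakly group-theoretical, and so is its neutral sector.
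\end{corollary}

\begin{proof}
The orbifold $(\Red_TZ)^P/\Aut(P)$ is a summand of $\Red_T(Z/G)$ by \cite[Theorem~3.3]{mw}. Its modular category is the equivariantization of the crossed category \cite{sw}, and it is weakly group-theoretical by Theorem~\ref{thmextended}. This property passes to quotients and subcategories \cite[Proposition~4.1]{eno2}.
\end{proof}

\begin{remark}
Weakly group-theoretical categories have integer Frobenius-Perron dimension, and their braid group representations have finite image \cite{gn}. So the reduction of an extended theory never contains the Fibonacci theory, or any other theory whose anyons are universal for quantum computation by braiding.
\end{remark}

\section{Application to the Crane-Frenkel problem}
For $T=\Sp^1$ we obtain statements about arbitrary lifts.

\begin{theorem}\label{thmfour}
Let $\cC$ be a modular category.
\begin{enumerate}[label=\textup{(\alph*)}]
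\item Suppose that $\cC$ has no symmetric fusion subcategory equal to its own centralizer, as is the case if $\dim\cC$ is not the square of an integer. Then every lift $I$ of $\cC$ along $\Sp^1$ satisfies
\[
I\big(W\#(\Sp^2\times\Sp^2)\big)=0=I\big(W\#\CP^2\#\overline{\CP}{}^2\big)
\]
for all $W=M[L;Q_1,\dots,Q_n]$, in particular for all $W=M\times\Sp^1$.
\item Suppose that all $d_x$ are positive. Then $\cC$ has a lift along $\Sp^1$ that is non-zero on $(\Sp^1\times\D^2\times\Sp^1)\#\CP^2\#\overline{\CP}{}^2$ if and only if $\cC$ is the Drinfeld center of $\Vect_G^\eta$ for a finite group $G$ and a class $\eta\in H^3(BG;\mathrm U(1))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U\subset\Sp^1$ be an interval. Partial surgery over $U$ along a small unknot is ordinary surgery on a trivial circle in a four-manifold. For framing $0$ it is the connected sum with $\Sp^2\times\Sp^2$, and for framing $1$ the connected sum with $\CP^2\#\overline{\CP}{}^2$ \cite[Section~5.2]{gs}. In case (a), Theorem~\ref{thmmain} forces $\omega_U=0$, and the vanishing follows from \eqref{eqnlift}. The criterion on $\dim\cC$ follows from \ref{F1}, because symmetric fusion categories have integer dimension.

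If a lift as in (b) exists, then $\omega_U\ne0$, and so $\omega_U\doteq\omega_\cE$ with $\cE=\cE'$. The $1$-framed unknot contributes the factor $\sum_{x\in\cE}\theta_xd_x^2$. In the notation of the proof of Lemma~\ref{lemalgebra}, this is the trace of $u$ on the regular representation of $\Gamma$. It is non-zero, so $u=1$, and positivity of the dimensions gives $\varepsilon=1$. Thus $\cE$ is a Tannakian subcategory with $\cE'=\cE$. Such a subcategory exists precisely in the centers of the categories $\Vect_G^\eta$ \cite{dgno0}.

For the converse, consider the four-dimensional homotopy quantum field theory with target $\Sp^1$ given by the sum over $G$-bundles \cite{fq} with action $\eta\times[\Sp^1]\in H^4(BG\times\Sp^1;\mathrm U(1))$, where $[\Sp^1]$ generates $H^1(\Sp^1;\mathbb Z)$. Reduce it along the identity of $\Sp^1$. The bundles with trivial holonomy in this direction form a summand. It is the three-dimensional Dijkgraaf-Witten theory of $(G,\eta)$, which is the Reshetikhin-Turaev theory of the center of $\Vect_G^\eta$ \cite{tv}. Since $BG\times\Sp^1$ is aspherical, the resulting lift is unchanged by connected sum with simply connected manifolds.
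\end{proof}

The category $\mathrm{SU}(2)_k$, $k\geq1$, has dimension $(k+2)/\big(2\sin^2\frac{\pi}{k+2}\big)$. This is rational only for $k=1,2,4$, where it equals $2$, $4$ and $12$. We conclude:

\begin{corollary}
The category $\mathrm{SU}(2)_k$ has no stable lift along any manifold of positive dimension if $k\notin\{1,2,4\}$, and none along a manifold of odd dimension if $k\ne2$. For $k\ne2$, all its lifts along $\Sp^1$ have the vanishing property of Theorem~\ref{thmfour}~\textup{(a)}.
\end{corollary}

\begin{example}
The distinction between odd and even $r$ in Theorem~\ref{thmmain} is necessary. Let $\cC$ be the pointed modular category of an abelian group $A$ of odd order with a non-degenerate quadratic form. The state space of a surface $\Sigma$ is the Schr\"odinger representation of the Heisenberg group of $H^1(\Sigma;A)$. A Lagrangian subgroup has a unique lift to the Heisenberg group that is invariant under $a\mapsto-a$, and this lift fixes a line (compare \cite{gh}). Contractions of such lines are non-zero, because the product of the two averaging projections has positive trace. So contraction corresponds to the composition of Lagrangian relations. A Heegaard splitting then shows that $\tau(M)$ spans the line of the image of $H^1(M;A)$.

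Now take $T=\CP^2$, so that $H^3(\Sigma\times T;A)=H^1(\Sigma;A)$. For a manifold $W$ over $T$, the image of $H^3(W;A)$ in $H^3(\partial W;A)$ is Lagrangian by Poincar\'e duality. Let $I(W)$ span its line. Then \eqref{eqnlift} follows from the Mayer-Vietoris sequence and $H^3(M\times T;A)=H^1(M;A)$. This lift never vanishes, so it is stable. For $|A|=3$ there is no subcategory with $\cE'=\cE$.
\end{example}

\begin{remark}
We end with two questions that the results above leave open. The first is the full converse of Theorem~\ref{thmmain}. We have constructed stable lifts for twisted Drinfeld doubles and for pointed categories of odd order, but not for all weakly group-theoretical modular categories.

The second is the existence of unstable lifts. Physical arguments \cite{dgnpy} obtain Galois conjugates of the Fibonacci theory by twisted circle reduction of Argyres-Douglas theories. If these four-dimensional theories define lifts in the sense of Definition~\ref{deflift}, Theorem~\ref{thmfour} shows that the lifts vanish after one stabilization. The same holds for any other solution of the Crane-Frenkel problem over $\C$ that satisfies the surgery formula. We make no claim about categorification in positive characteristic.
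\end{remark}

\end{document}
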